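\documentclass{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\theoremstyle{definition}
\newtheorem*{question}{Question}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Corners, progressions and the primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a set $A\subset\{1,\dots,N\}^2$ with no corner $(x,y)$, $(x+d,y)$, $(x,y+d)$ for which $d+1$ is prime has $O(N^2\exp(-(\log N)^c))$ elements, where $c>0$ is absolute. A saving of the same shape follows for sets of integers with no three-term progression of such a common difference. Both bounds are best possible apart from the value of $c$.
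\end{abstract}

\maketitle

\section{Introduction}

Our aim is the result below, in which a \emph{corner of side $d$} is a triple of points $(x,y)$, $(x+d,y)$, $(x,y+d)$.

\begin{theorem}\label{thm.main}
There are absolute constants $c_0,C_0>0$ with the following property. Suppose that $N\geq C_0$ and that $A\subset\{1,\dots,N\}^2$ has $\rho N^2$ elements, where $\rho\geq\exp(-(\log N)^{c_0})$. Then $A$ contains a corner of side $p-1$ with $p$ prime. Indeed, the number of such corners is at least
\[
\exp\bigl(-(\log(3/\rho))^{C_0}\bigr)\frac{N^3}{\log N}.
\]
\end{theorem}

By projection we obtain a version of Roth's theorem.

\begin{corollary}\label{cor.roth}
If $A\subset\{1,\dots,N\}$ contains no progression $x$, $x+(p-1)$, $x+2(p-1)$ with $p$ prime, then $|A|=O(N\exp(-(\log N)^c))$, where $c>0$ is absolute.
\end{corollary}

In particular, such a progression occurs in every set of positive integers whose reciprocals have divergent sum.

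The subject begins with the two-point pattern $x$, $x+(p-1)$, which S\'ark\"ozy \cite{Sar} found in every set of positive density. For sets avoiding it, Ruzsa and Sanders \cite{RS} obtained the bound $O(N\exp(-c\sqrt[4]{\log N}))$, Wang \cite{Wan} improved the exponent, and Green \cite{Gre} proved a power saving.

Much less has been known for three points. The qualitative form of Corollary \ref{cor.roth} is due to Frantzikinakis, Host and Kra \cite{FHK}, and that of Theorem \ref{thm.main} to Bergelson, Leibman and Ziegler \cite{BLZ}. In the setting of the corollary, Tao and Ter\"av\"ainen \cite{TT} showed that
\[
|A|=O(N\exp(-(\log\log\log N)^c)).
\]
The best bound until now has been
\[
|A|=O(N\exp(-(\log\log N)^c)),
\]
proved by Leng \cite{Len} in the absence of exceptional zeros, and unconditionally by Krause, Mousavi, Tao and Ter\"av\"ainen \cite{KMTT}. This saves less than any power of $\log N$.

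When the difference is unrestricted, bounds of the shape we obtain are the theorems of Kelley and Meka \cite{KM} for progressions, and of Jaber, Liu, Lovett, Ostuni and Sawhney \cite{JLLOS} for corners. We rely heavily on the methods of both papers. That shape cannot be improved, because of the following construction of Behrend \cite{Beh}.

\begin{theorem}
For every $N\geq2$, some subset of $\{1,\dots,N\}$ with at least $N\exp(-O(\sqrt{\log N}))$ elements contains no non-trivial three-term progression.
\end{theorem}

Thus there is no analogue of Green's power saving for three points, and neither $c_0$ nor $c$ can exceed $1/2$. We have not tried to optimize them.

Our method does not reach longer progressions. Quasi-polynomial bounds in Szemer\'edi's theorem have been announced in \cite{OAI}, but we need information about the distribution of the common differences which we do not know how to extract from such a bound alone. This leaves an obvious problem.

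\begin{question}
Does Corollary \ref{cor.roth} hold for progressions of each length $k\geq4$, with constants depending on $k$?
\end{question}

\section{An outline of the argument}

The established approach goes back to \cite{FHK}. If $A$ contains a proportion $1/M$ of all possible corners then, in counting those of side $p-1$, we may replace the von Mangoldt function by anything within a small multiple of $1/M$ of it in the $U^3$-norm. To replace it by a constant one restricts to sides divisible by every prime up to a power of $M$. This forces $N$ to be exponential in a power of $M$, and a logarithm is lost.

We shall remove the primes up to a power of $\log M$ in this way, and sieve by the rest. In \S\ref{sec.primes} we show that the sieve succeeds as soon as no residue class of moderate modulus contains more than a bounded multiple of its share of the sides. Upper bounds would not ordinarily be enough for this. They are here because the sifted sum is close to the value at $-1$ of a polynomial of low degree, which the upper bounds control on a long interval.

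It remains to find a weighted family of corners in $A$ whose sides satisfy these upper bounds, with $M$ independent of the range of moduli. This is Proposition \ref{prop.sides}. We cannot quote it from \cite{JLLOS}, so we give a complete proof. We follow the strategy of that paper, which in turn builds on Shkredov's \cite{Shk}, but we allow the density to increase on residue classes and we replace regular Bohr sets by the smooth measures of \S\ref{sec.smooth}. The analytic tools are in \S\S\ref{sec.ap} and \ref{sec.graphs}, the iteration is in \S\ref{sec.iteration}, and the corners are counted in \S\ref{sec.sides}. The two halves of the argument are joined in \S\ref{sec.proof}.

\section{Notation}\label{sec.notation}

We write $[N]:=\{1,\dots,N\}$ and $e(\theta):=\exp(2\pi i\theta)$, and $\|\theta\|$ is the distance from $\theta\in\T$ to $0$. A measure is a non-negative summable function. We put $\nu(f):=\sum_xf(x)\nu(x)$ and $\wh\nu(\theta):=\sum_x\nu(x)e(-\theta x)$, and $x\sim\nu$ means that $x$ has law $\nu$. Random variables are independent unless their definitions say otherwise. To \emph{normalize} a measure is to divide it by its mass.

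For finitely supported $h:\Z\to\C$ the Gowers norm is given by
\[
\|h\|_{U^3(\Z)}^8:=\sum_{n\in\Z,\,k\in\Z^3}\ \prod_{\omega\in\{0,1\}^3}\mathcal{C}^{|\omega|}h(n+\omega\cdot k),
\]
where $\mathcal{C}$ is complex conjugation, and $\|h\|_{U^3[X]}:=\|h1_{[X]}\|_{U^3(\Z)}/\|1_{[X]}\|_{U^3(\Z)}$. These norms are unchanged when $h$ is multiplied by a character $e(\theta n)$.

Throughout, $\eps$ is a sufficiently small absolute constant whose reciprocal is an integer, and $s$ is an even integer which is sufficiently large in terms of $\eps$. Implied constants are absolute and do not depend on $\eps$. We put
\[
P:=s^8,\quad \ell:=s^{25},\quad L:=\ell^4,\quad D:=L^5\quad\textrm{and}\quad J:=\ell^9D.
\]

\section{A prime number theorem for admissible measures}\label{sec.primes}

Call a probability measure $g$ on $[X]$ \emph{$(M,Q)$-admissible} if
\begin{enumerate}
\item[(A1)] $g(n)\leq M/X$ for all $n$;
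\item[(A2)] $|g(h)|\leq M\|h\|_{U^3[X]}$ for all $h:[X]\to\C$;
\item[(A3)] $g(v+q\Z)\leq100/q$ for all integers $v$ and $1\leq q\leq Q$.
\end{enumerate}
Put $W:=\exp((\log N)^{1/10})$ and $\Lambda_W(n):=\prod_{p<W}\frac{p}{p-1}1_{p\nmid n}$, and let $\Lambda$ be the von Mangoldt function. The one deep fact about primes which we quote combines \cite[Theorem 2]{Len} (see also \cite[Proposition 4.6]{MTW}) with \cite[Theorem 2.5]{TT}.

\begin{theorem}\label{thm.uniformity}
There is an absolute $c_1>0$ such that for each large $N$ one of the following holds.
\begin{enumerate}
\item $\|\Lambda-\Lambda_W\|_{U^3[N]}\leq\exp(-(\log N)^{c_1})$.
\item There is a primitive real character $\chi$ of conductor $q_*<W$, and a zero $\beta_*\in(0,1)$ of its $L$-function, such that $\wt\Lambda(n):=\Lambda_W(n)(1-\chi(n)n^{\beta_*-1})$ satisfies
\[
\|\Lambda-\wt\Lambda\|_{U^3[N]}\leq\exp(-(\log N)^{c_1})\quad\textrm{and}\quad\|\wt\Lambda-\Lambda_W\|_{U^3[N]}\ll q_*^{-c_1}.
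\]
\end{enumerate}
\end{theorem}

In the second case $1-\beta_*\gg1/q_*$ by \cite[Chapter 14]{Dav}.

We now come to the sieve. The appeal to Markov's inequality at the end of the proof is modelled on its use by Nisan and Szegedy \cite{NS} for Boolean functions.

\begin{lemma}[Sieve lemma]\label{lem.sieve}
Suppose that $K$ is a large integer, $\log N\geq K^{300}$, and $m\leq W$ is divisible by every prime up to $K^{25}$. Put $X:=\lfloor(N-1)/m\rfloor$ and $M:=e^K$. If $g$ is $(M,\exp(K^6))$-admissible on $[X]$ then
\[
\sum_ng(n)\Lambda_W(mn+1)\geq1/2.
\]
\end{lemma}

\begin{proof}
Let $\mathcal{P}'$ be the set of primes $p<W$ not dividing $m$, and let $\mathcal{P}$ consist of those which are at most $M^{16}$. Put $\xi_p(n):=(p1_{p|mn+1}-1)/(p-1)$ and, for $t\in\C$,
\[
H_t:=\prod_{p\in\mathcal{P}}(1+t\xi_p)=\sum_jt^jh_j,\qquad H'_t:=\prod_{p\in\mathcal{P}'}(1+t\xi_p)=\sum_jt^jh'_j.
\]
Since $\Lambda_W(mn+1)\geq H'_{-1}(n)$, it is enough to show that $g(H'_{-1})=1+O(1/K)$.

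Write $\|\cdot\|_*$ for the normalized $U^3$-norm of a periodic function over a complete period. The function $\xi_p$ is bounded by $1$, has mean $0$, and $|\xi_p|$ has mean $2/p$. The forms $n+\omega\cdot k$ are pairwise independent modulo $p$, so if $R\geq1$ and all $|t_\omega|\leq R$ then
\[
\E_{n,k\bmod p}\prod_\omega\bigl(1+t_\omega\xi_p(n+\omega\cdot k)\bigr)=1+O(R^8/p^2).
\]
All our primes exceed $K^{25}$, so the Chinese remainder theorem gives $\|H_t\|_*\ll1$ for $|t|\leq8K^3$. Similarly, for $|t|\leq2$,
\[
\|H'_t-H_t\|_*^8=\|H_t\|_*^8\sum_{\Omega\subset\{0,1\}^3}(-1)^{|\Omega|}\bigl(1+O(M^{-16})\bigr)\ll M^{-16}.
\]
By Cauchy's integral formula, $\|h_j\|_*\ll(8K^3)^{-j}$ and $\|h'_j-h_j\|_*\ll2^{-j}M^{-2}$.

Suppose that $j\leq j_1:=\lceil\sqrt{\log N}\rceil$. Each of $h_j$ and $h'_j-h_j$ is a sum of at most $W^j$ functions which are bounded by $1$ and have period at most $W^j$. The eighth power of the $U^3[X]$-norm is an average over the lattice points of a convex body of diameter $O(X)$ and volume $\gg X^4$. For these functions it therefore differs from the complete average by $O(W^{16j}/X)=O(N^{-4/5})$. Hence, by (A2),
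\begin{equation}\label{eqn.coefficients}
|g(h_j)|\ll M(8K^3)^{-j}+MN^{-1/10},\qquad|g(h'_j-h_j)|\ll2^{-j}M^{-1}+MN^{-1/10}.
\end{equation}
For the larger $j$, let $\tau_3$ be the ternary divisor function and note that
\[
\sum_{j>j_1}|h'_j(n)|\leq2^{-j_1}\prod_{p\in\mathcal{P}'}(1+2|\xi_p(n)|)\ll2^{-j_1}\tau_3(mn+1)\log N.
\]
By (A1) the $g$-average of this is $O(2^{-j_1}Mm\log^3N)=O(1/M)$. Altogether
\[
g(H'_{-1})=\Phi(-1)+O(1/M),\quad\textrm{where}\quad\Phi(t):=\sum_{j\leq K}g(h_j)t^j.
\]

We claim that $\Phi(t)=O(1)$ for $0\leq t\leq K^3$. By (\ref{eqn.coefficients}), extending the sum defining $\Phi(t)$ to $j\leq K^4$ changes it by $O(1/M)$. Form a random set $\mathcal{S}\subset\mathcal{P}$ by including each $p$ independently with probability $t/(p-1)$. The extended sum is the expectation of
\[
\Sigma:=\sum_{\mathcal{R}\subset\mathcal{S},\ |\mathcal{R}|\leq K^4}\ \sum_ng(n)\prod_{p\in\mathcal{R}}(p1_{p|mn+1}-1).
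\]
A product of at most $K^4$ primes from $\mathcal{P}$ is at most $\exp(K^6)$, so (A3) applies to it. If $|\mathcal{S}|\leq K^4$ and $q$ is the product of the elements of $\mathcal{S}$, then $\Sigma=q\,g(\{n:q|mn+1\})\in[0,100]$. Otherwise, each inner sum is at most $100\cdot2^{|\mathcal{R}|}$ in modulus, and so $|\Sigma|\leq100\cdot3^{|\mathcal{S}|}\leq100\cdot2^{-K^4}6^{|\mathcal{S}|}$. Since $\E6^{|\mathcal{S}|}\leq\exp(10K^3\log K)$, the claim follows.

Markov's inequality says that differentiating a polynomial of degree at most $K$ multiplies its supremum norm on $[0,T]$ by at most $2K^2/T$. Taking $T=K^3$ we get $|\Phi^{(j)}(0)|\ll(2/K)^j$ for all $j$. As $\Phi(0)=1$, Taylor's formula gives $\Phi(-1)=1+O(1/K)$.
\end{proof}

As in \cite{RS}, an exceptional character of small conductor is handled by making the conductor divide the common difference.

\begin{proposition}\label{prop.primes}
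There is an absolute $C_1\geq300$ such that, if $K$ is a large integer and $\log N\geq K^{C_1}$, then some positive integer $m_0\leq\exp(2K^{26})$ has the following property. Whenever $m\leq m_0\exp(K^8)$ is a positive multiple of $m_0$, and $g$ is $(e^K,\exp(K^6))$-admissible on $[X]$ with $X:=\lfloor(N-1)/m\rfloor$, we have
\[
g(\{n:mn+1\textrm{ is prime}\})\geq\exp(-2K^{26})/\log N.
\]
\end{proposition}

\begin{proof}
Expanding $1_{1+m\Z}$ in additive characters and using (A2), we have for any $h:[N]\to\C$ that
\begin{equation}\label{eqn.dilate}
\Bigl|\sum_ng(n)h(mn+1)\Bigr|\ll e^K\bigl(m^{1/2}\|h\|_{U^3[N]}+X^{-1/2}|h(1)|\bigr).
\end{equation}
Below $h(1)=O(\log N)$, so the last term is negligible. Let $m_1\leq\exp(2K^{25})$ be the product of the primes up to $K^{25}$, and take $C_1\geq27/c_1$.

First suppose that the second case of Theorem \ref{thm.uniformity} holds with $q_*\leq\exp(K^{26})$, and put $m_0:=m_1q_*$. Then $\chi(mn+1)=1$, so for $n\geq1$
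\[
\wt\Lambda(mn+1)\geq(1-2^{\beta_*-1})\Lambda_W(mn+1)\gg\exp(-K^{26})\Lambda_W(mn+1).
\]
Lemma \ref{lem.sieve} and (\ref{eqn.dilate}) with $h=\Lambda-\wt\Lambda$ give
\begin{equation}\label{eqn.lambdalower}
\sum_ng(n)\Lambda(mn+1)\gg\exp(-K^{26}).
\end{equation}
Otherwise put $m_0:=m_1$. Then $m\leq\exp(3K^{25})$ and $\|\Lambda-\Lambda_W\|_{U^3[N]}\ll\exp(-c_1K^{26})$, so (\ref{eqn.lambdalower}) follows from Lemma \ref{lem.sieve} and (\ref{eqn.dilate}) with $h=\Lambda-\Lambda_W$.

By (A1), proper prime powers contribute $O(e^KmN^{-1/2}\log N)$ to (\ref{eqn.lambdalower}). This is negligible, and the result follows since $\Lambda\leq\log N$ on $[N]$.
\end{proof}

\section{Smooth measures}\label{sec.smooth}

From here to the end of \S\ref{sec.sides} we fix positive integers $N$ and $m_0$ and a real $Q\geq2$. We put $V:=Q^{5J^2}$ and assume that
\begin{equation}\label{eqn.standing}
m_0V^J\leq N^{1/2}.
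\end{equation}
A \emph{frame} is a triple $\B=(\Gamma,\lambda,m)$ with $\Gamma\subset\T$ finite, $\lambda\geq1$ and $m$ a positive integer. We write
\[
\|t\|_\B:=\lambda\Bigl(\frac{|t|}{N}+\sum_{\theta\in\Gamma}\|\theta t\|\Bigr)\quad\textrm{and}\quad\B^+:=(\Gamma,e^D\lambda,m).
\]
The frame $(\Gamma',\lambda',m')$ is an \emph{$R$-refinement} of $\B$ if
\[
\Gamma\subset\Gamma',\quad|\Gamma'\setminus\Gamma|\leq R,\quad\lambda\leq\lambda'\leq e^R\lambda,\quad m|m'\quad\textrm{and}\quad m'\leq V^Rm.
\]
An $R'$-refinement of an $R$-refinement is an $(R+R')$-refinement. All the frames we need will be $J$-refinements of $\B_0:=(\emptyset,1,m_0)$, and we assume this of every frame in the lemmas below and their proofs. The assumption is checked in \S\ref{sec.iteration}.

A probability measure $\nu$ on $\Z$ is \emph{$\B$-smooth} if
\[
\nu(x+t)\leq\exp(\|t\|_\B)\nu(x)\quad\textrm{for all }x\in\Z\textrm{ and }t\in m\Z.
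\]
Smoothness is preserved by translation, reflection, convex combination, conditioning on a class modulo $m$, and refinement of the frame. If $\nu$ is $\B$-smooth and $t\in m\Z$ then $\nu(x+t)\geq\exp(-\|t\|_\B)\nu(x)$, whence
\begin{equation}\label{eqn.tv}
\sum_x|\nu(x+t)-\nu(x)|\leq2\|t\|_\B.
\end{equation}
The basic example is
\[
\beta_\B(t):=Z_\B^{-1}\exp(-\|t\|_\B)1_{m\Z}(t),
\]
where $Z_\B$ is the normalizing constant. Exponential weights of this kind were used by Green \cite[\S4]{GreReg}, following Tao. Every $\B$-smooth $\nu$ satisfies
\begin{equation}\label{eqn.sup}
\nu(x)\leq Z_\B^{-1}\nu(x+m\Z).
\end{equation}

\begin{lemma}\label{lem.bohr}
We have $\wh{\beta_\B}\geq0$, $e^{-2J^2}\leq mZ_\B/N\leq3$ and $\E_{t\sim\beta_\B}\|t\|_\B\leq4J^2$.
\end{lemma}

\begin{proof}
The $n$th Fourier coefficient of $\theta\mapsto\exp(-\lambda\|\theta\|)$ is
\[
\frac{2\lambda(1-(-1)^ne^{-\lambda/2})}{\lambda^2+4\pi^2n^2},
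\]
which is positive, and at least $1/2\lambda$ when $n=0$. The Fourier transform of $\exp(-\lambda|t|/N)1_{m\Z}(t)$ is a Poisson kernel. It is positive, and its value at $0$ is $\coth y$, where $y:=\lambda m/2N$. Thus $Z_\B\wh{\beta_\B}$ is a positive combination of translates of this kernel, and
\[
(2\lambda)^{-|\Gamma|}\coth y\leq Z_\B\leq\coth y.
\]
The bounds on $Z_\B$ follow from $1/y\leq\coth y\leq1+1/y$. Moreover
\[
\E\exp(\|t\|_\B/2)\leq Z_\B^{-1}\coth(y/2)\leq2(2\lambda)^{|\Gamma|},
\]
and Jensen's inequality gives the last assertion.
\end{proof}

It follows that
\begin{equation}\label{eqn.shift}
\E_{t\sim\beta_{\B'}}\|t\|_\B\leq e^{-D/2}\quad\textrm{whenever $\B'$ is $\B^+$ or a refinement of it.}
\end{equation}
By (\ref{eqn.tv}), adding $\pm t$ to a variable with a $\B$-smooth law then changes the joint law of all the variables, including $t$, by $O(e^{-D/2})$ in total variation. We refer to this as \emph{shifting}.

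A function $a:\Z\to[0,\infty)$ is \emph{$(\B,R)$-spread} if $\nu(a)\leq1$ for every $\nu$ which is smooth for some $R$-refinement of $\B$. Its translates and its reflection are then also spread, and it is $(\B',R-R')$-spread for every $R'$-refinement $\B'$ of $\B$ with $R'\leq R$.

\begin{lemma}\label{lem.spread}
Suppose that $\nu$ is $\B$-smooth, $\nu(S)\geq\exp(-s^{17})$ and $R\geq1$. Then there are an $\ell R$-refinement $\B'$ of $\B$, a $\B'$-smooth $\nu'$ and a $(\B',R)$-spread multiple $a$ of $1_S$ such that $\nu'(a)\geq1-\eps$ and $\|a\|_\infty\leq1/\nu(S)$.
\end{lemma}

\begin{proof}
Let $\rho_i$ be the supremum of $\nu'(S)$ over measures which are smooth for an $iR$-refinement of $\B$. This is non-decreasing and lies in $[\nu(S),1]$, so $\rho_i>(1-\eps)\rho_{i+1}$ for some $i<\ell$. Take $a:=1_S/\rho_{i+1}$, and choose $\B'$ and $\nu'$ nearly attaining $\rho_i$.
\end{proof}

\section{Almost-periodicity}\label{sec.ap}

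The first lemma adapts the method of Croot and Sisask \cite{CS} to smooth measures. It is combined with Chang's lemma \cite{Cha} in the manner of Sanders \cite{San} and of Schoen and Sisask \cite{SS}.

\begin{lemma}\label{lem.ap}
Suppose that $\sigma_1,\sigma_2$ are $\B$-smooth, $\mu_i\leq e^L\sigma_i$ are probability measures, and $S\subset\Z$. Then some $\nu$, smooth for a $2D$-refinement of $\B$, has $\nu(S)\geq\mu_1\ast\mu_2(S)-O(\eps)$.
\end{lemma}

\begin{proof}
Write $\B=(\Gamma,\lambda,m)$, $\beta:=\beta_{\B^+}$, $\delta:=\eps/L$ and $n:=L^3/\eps^2$. Put
\[
\phi(y):=\E_{x\sim\mu_1}1_S(x+y)\quad\textrm{and}\quad\psi(w):=\E_{y\sim\mu_2}\phi(y+w),
\]
so that $\psi(0)=\mu_1\ast\mu_2(S)$.

For $\mathbf{x}\in\Z^n$ let $\phi_{\mathbf{x}}(y):=n^{-1}\sum_i1_S(x_i+y)$, and call $\mathbf{x}$ \emph{good} if $|\phi_{\mathbf{x}}-\phi|\leq\delta$ outside a set of $\sigma_2$-measure at most $4e^{-2L}$. By Hoeffding's inequality the good tuples have $\mu_1^n$-measure at least $1/2$, and hence $\sigma_1^n$-measure at least $e^{-nL}/2$. Translating them by $(t,\dots,t)$, where $t\in m\Z$ and $\|t\|_\B\leq1/n$, changes the latter by a factor of at most $e$. Such $t$ have $\beta$-measure at least $1/2$ by (\ref{eqn.shift}). By averaging there is an $\mathbf{x}$ for which
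\[
T:=\{t\in m\Z:\|t\|_\B\leq1/n\textrm{ and }\mathbf{x}+(t,\dots,t)\textrm{ is good}\}
\]
has $\beta(T)\geq e^{-2nL}$.

If $w\in m\Z$ has $\|w\|_\B\leq1$ and $y\sim\mu_2$, then the law of $y+w$ is at most $e^{L+1}\sigma_2$. Therefore
\[
|\psi(w)-\E_{y\sim\mu_2}\phi_{\mathbf{x}}(y+w+t)|\leq2\delta\quad\textrm{for all }t\in T.
\]
Using this twice gives $|\psi(w+t-t')-\psi(w)|\leq4\delta$ for $t,t'\in T$ and $\|w\|_\B\leq1/2$. Let $\tau$ be $\beta$ conditioned on $T$, and from now on let $w:=\sum_{i=1}^L(t_i-t_i')$ with $t_i,t'_i\sim\tau$. Then we always have
\begin{equation}\label{eqn.periods}
\|w\|_\B\leq\eps\quad\textrm{and}\quad\psi(w)\geq\psi(0)-4\eps.
\end{equation}

Next we examine $\Xi:=\{\theta:|\wh\tau(\theta)|\geq1/2\}$. Put $D_0:=20nL$, and call a finite $\Delta\subset\Xi$ \emph{independent} if $|\wh\beta(\sum_{\gamma\in\Delta}k_\gamma\gamma)|\leq3^{-D_0}$ for all non-zero $k\in\{-1,0,1\}^\Delta$. Suppose that such a set has size $D_0$. Choose unimodular $z_\gamma$ so that $F(t):=\sum_{\gamma\in\Delta}\Re(z_\gamma e(\gamma t))$ has $\tau(F)\geq D_0/2$. We apply Jensen's inequality on one side. On the other we use $e^{v/2}\leq\cosh(1/2)+v\sinh(1/2)$ for $|v|\leq1$ and expand the product. This gives
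\[
e^{-2nL}e^{D_0/4}\leq\beta(e^{F/2})\leq2\cosh(1/2)^{D_0}\leq2e^{D_0/8},
\]
which is false. So there is a maximal independent set $\Delta$, and $|\Delta|<D_0$.

By maximality, each $\theta\in\Xi$ differs by a $\{-1,0,1\}$-combination of $\Delta$ from some $\theta'$ with $|\wh\beta(\theta')|>3^{-D_0}$. By (\ref{eqn.tv}), $|1-e(\theta't)||\wh\beta(\theta')|\leq2\|t\|_{\B^+}$ for $t\in m\Z$. Hence, with $\B':=(\Gamma\cup\Delta,e^D\lambda,m)$,
\begin{equation}\label{eqn.chang}
|1-e(\theta t)|\leq3^{D_0+1}\|t\|_{\B'}\quad\textrm{for all }\theta\in\Xi\textrm{ and }t\in m\Z.
\end{equation}

Finally put
\[
\wt\psi(v):=\sum_{y:\,\sigma_2(y)>0}\frac{\mu_2(y)}{\sqrt{\sigma_2(y)}}\cdot\sqrt{\sigma_2(y+v)}\,\phi(y+v).
\]
Smoothness gives $|\wt\psi(v)-\psi(v)|\leq\|v\|_\B$ when $v\in m\Z$ and $\|v\|_\B\leq1$. The squares of the two factors have sums at most $e^L$ and $1$, so the Fourier transform of $\wt\psi$ has $L^1$-norm at most $e^{L/2}$. If $t\in m\Z$ and $\|t\|_{\B'}\leq e^{-D/3}$ then, by (\ref{eqn.chang}),
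\[
|\E\wt\psi(w+t)-\E\wt\psi(w)|\leq e^{L/2}\sup_\theta|\wh\tau(\theta)|^{2L}|1-e(\theta t)|\leq\eps.
\]
For such $t$ we get $\E\psi(w+t)\geq\psi(0)-O(\eps)$ from (\ref{eqn.periods}). By (\ref{eqn.shift}), a random $t\sim\beta_{(\B')^+}$ is of this kind with probability at least $1-\eps$. We may therefore take $\nu$ to be the law of $x+y+w+t$ with $x\sim\mu_1$ and $y\sim\mu_2$, which is $(\B')^+$-smooth.
\end{proof}

We combine this with the sifting argument of Kelley and Meka \cite{KM}; see also \cite{BS}.

\begin{proposition}\label{prop.rectangle}
Suppose that $h\leq e^\ell$ is $(\B,3D)$-spread and $\nu_1,\nu_2$ are $\B$-smooth. Then for all $f_1,f_2:\Z\to[0,1]$,
\[
\E_{x\sim\nu_1,\,y\sim\nu_2}f_1(x)f_2(y)h(x+y)\leq(1+O(\eps))\nu_1(f_1)\nu_2(f_2)+e^{-\ell}.
\]
\end{proposition}

\begin{proof}
Put $H(y):=\E_{x\sim\nu_1}f_1(x)h(x+y)$, $n:=\ell^2$ and $\gamma:=\|H\|_{L^n(\nu_2)}$. We may assume that $\gamma\geq e^{-\ell}$ and $\nu_2(f_2)\geq e^{-2\ell}$. By H\"older's inequality the left-hand side is at most $\gamma\nu_2(f_2)^{1-1/n}\leq(1+\eps)\gamma\nu_2(f_2)$, so it suffices to prove that $\gamma\leq(1+O(\eps))\nu_1(f_1)$.

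Let $S:=\{H\geq(1-\eps)\gamma\}$ and $\chi:=1-\eps^{-1}1_{\Z\setminus S}$, so that $\nu_2(\chi H^n)\geq\gamma^n/2$. Expand $H^n$ using $x_1,\dots,x_n\sim\nu_1$, and shift $y$ to $y+u$ and each $x_i$ to $x_i-u$, where $u\sim\beta_{\B^+}$. We obtain
\[
\E\,\chi(y+u)\prod_if_1(x_i-u)\prod_ie^{-\ell}h(x_i+y)\geq e^{-2n\ell}/4\geq e^{-L}.
\]
Fix $x_1,\dots,x_n$ for which this persists, and call the two products $G_1(u)$ and $G_2(y)$. They take values in $[0,1]$, and both have mean at least $e^{-L}$ since $\chi\leq1$. Let $\mu_1$ and $\mu_2$ be the normalizations of $G_1\beta_{\B^+}$ and $G_2\nu_2$. Then $\mu_1\ast\mu_2(\chi)>0$, that is $\mu_1\ast\mu_2(S)>1-\eps$. Lemma \ref{lem.ap}, applied to $\B^+$, gives a measure $\nu$ which is smooth for a $3D$-refinement of $\B$ and has $\nu(S)\geq1-O(\eps)$. As $h$ is spread,
\[
(1-O(\eps))\gamma\leq\nu(H)\leq\nu_1(f_1).\qedhere
\]
\end{proof}

\section{Some graph lemmas}\label{sec.graphs}

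In this section all measures are on $\Z$ and have mass at most $1$. Given one of them, $\mu_3$, and bounded real functions $F,F'$ on $\Z^2$, we write
\[
\deg F(y):=\int F(y,z)\,d\mu_3(z),\qquad\langle F,F'\rangle(x,y):=\int F(x,z)F'(y,z)\,d\mu_3(z).
\]
The first lemma is a form of the relative sifting theorem of \cite{JLLOS}. Its point is that the errors allowed in (\ref{eqn.Frect}) are much larger than the reciprocal of the upper bound on $F$.

\begin{lemma}\label{lem.relative}
Suppose that $e^{-2s}\leq\alpha\leq2$, that $0\leq F\leq T\leq\exp(s^{16})$ on $\Z^2$, and that for all $f,f':\Z\to[0,1]$ we have
\begin{align}
\iint T(y,z)f(y)f'(z)\,d\mu\,d\mu_3&\leq2\mu(f)\mu_3(f')+e^{-\ell/2},\label{eqn.Trect}\\
\iint F(y,z)f(y)f'(z)\,d\mu\,d\mu_3&\leq\alpha\mu(f)\mu_3(f')+e^{-s^4/2}\mu(f)+e^{-s^{10}}.\label{eqn.Frect}
\end{align}
Then $\|\langle F,F\rangle\|_{L^P(\mu\times\mu)}\leq(1+O(\eps))\alpha^2$.
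\end{lemma}

\begin{proof}
Put $B:=\exp(s^{16})$, $r:=s^2$ and $\theta:=\exp(-s^{10}/4)$. If $f':\Z\to[0,B^r]$ then
\begin{equation}\label{eqn.typical}
\int T(y,z)f'(z)\,d\mu_3(z)\leq2\mu_3(f')+e^{-\ell/8}
\end{equation}
outside a set of $y$ of measure $e^{-\ell/4}$, as one sees by taking $f$ in (\ref{eqn.Trect}) to be the indicator of that set. Using this with $f'=1$ and with $f'=F(y',\cdot)$ shows that $\langle F,F\rangle\leq7$ outside a set of measure $2e^{-\ell/4}$. That set contributes at most $2e^{-\ell/4}B^{2P}\leq\alpha^{2P}$ to the $P$th moment. Since also $3\theta\cdot7^P\leq\alpha^{2P}$, it suffices to show that
\[
S:=\{(y,y'):\langle F,F\rangle(y,y')>(1+\eps)^4\alpha^2\}
\]
has measure at most $3\theta$. Suppose not. Then there is a $y$ such that
\begin{enumerate}
\item $Y:=\{y':(y,y')\in S\}$ has $\mu(Y)\geq\theta$;
\item $\deg F(y)\leq(1+\eps)\alpha$;
\item (\ref{eqn.typical}) holds with $f'=\prod_{i=1}^rF(y_i,\cdot)$ outside a set of $(y_1,\dots,y_r)$ of measure $e^{-\ell/8}$.
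\end{enumerate}
Indeed, the first holds on a set of measure more than $2\theta$. The second fails on a set of measure at most $\theta$, by (\ref{eqn.Frect}) with $f'=1$, and the third on a set of measure at most $e^{-\ell/8}$, by Fubini's theorem.

Let $h(z):=\mu(Y)^{-1}\int_YF(y',z)\,d\mu(y')$. Taking $f=1_Y$ in (\ref{eqn.Frect}) and (\ref{eqn.Trect}) gives
\[
\mu_3(\{h>(1+\eps)\alpha\})\leq e^{-s^4/3}\quad\textrm{and}\quad\mu_3(\{h>3\})\leq\theta^{-1}e^{-\ell/2}.
\]
As $h\leq B$ and $\alpha^r\geq\exp(-2s^3)$, it follows that $\mu_3(h^r)\leq2((1+\eps)\alpha)^r$. Expanding $h^r$ and using (3),
\[
\int F(y,z)h(z)^r\,d\mu_3\leq2\mu_3(h^r)+e^{-\ell/8}(1+\theta^{-r}B^{r+1})\leq5((1+\eps)\alpha)^r.
\]
Now the definition of $Y$, H\"older's inequality and (2) yield
\[
(1+\eps)^4\alpha^2<\int F(y,z)h(z)\,d\mu_3\leq5^{1/r}((1+\eps)\alpha)^{2-1/r}\leq(1+\eps)^3\alpha^2,
\]
a contradiction.
\end{proof}

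The second lemma is the positivity argument of \cite{KM}, in the form for graphs used by Kelley, Lovett and Meka \cite{KLM}.

\begin{lemma}\label{lem.flat}
Suppose that $\alpha>0$, $\eps\leq\delta\leq1/2$, and $F_1,F_2\geq0$ are bounded and satisfy $\|\langle F_i,F_i\rangle\|_{L^P(\mu_i\times\mu_i)}\leq(1+\delta)\alpha^2$. Put $Y_i:=\{\deg F_i\geq(1-\delta)\alpha\}$. Then
\[
\|\langle F_1,F_2\rangle\|_{L^P(\mu_1\times\mu_2)}\leq(1+\delta)\alpha^2,
\]
and $\langle F_1,F_2\rangle\geq(1-O(\delta))\alpha^2$ on $Y_1\times Y_2$ outside a set of measure $\exp(-s^7)$.
\end{lemma}

\begin{proof}
For bounded real $G_1,G_2$ and $n\geq1$ we have
\[
\iint\langle G_1,G_2\rangle^n\,d\mu_1\,d\mu_2=\int\prod_{i=1}^2\Bigl(\int\prod_{j=1}^nG_i(y,z_j)\,d\mu_i(y)\Bigr)d\mu_3^n(z).
\]
The same identity shows that all moments of $\langle G_i,G_i\rangle$ are non-negative. For even $n$ the Cauchy--Schwarz inequality gives
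\begin{equation}\label{eqn.decouple}
\|\langle G_1,G_2\rangle\|_n^2\leq\|\langle G_1,G_1\rangle\|_n\|\langle G_2,G_2\rangle\|_n,
\end{equation}
and the first assertion follows.

For the second, restrict $\mu_i$ to $Y_i$ and scale down each row of $F_i$ so that its degree is exactly $\alpha':=(1-\delta)\alpha$. Make $\mu_3$ a probability measure by adjoining a point at which the $F_i$ vanish. With $G_i:=F_i-\alpha'$ we then have $\langle F_i,F_j\rangle=\alpha'^2+\langle G_i,G_j\rangle$. Choose an even $n\in[\delta P,2\delta P]$. Keeping one term of the binomial expansion,
\[
((1+\delta)\alpha^2)^P\geq\binom{P}{n}\alpha'^{2(P-n)}\|\langle G_i,G_i\rangle\|_n^n.
\]
Since $\binom{P}{n}\geq(P/n)^n$, we get $\|\langle G_i,G_i\rangle\|_n\ll\delta\alpha^2$, and so $\|\langle G_1,G_2\rangle\|_n\ll\delta\alpha^2$ by (\ref{eqn.decouple}). Hence $|\langle G_1,G_2\rangle|\ll\delta\alpha^2$ outside a set of measure $e^{-n}\leq\exp(-s^7)$.
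\end{proof}

\section{The iteration}\label{sec.iteration}

We identify $\Z^2$ with $\Pi:=\{(x,y,z)\in\Z^3:x+y+z=0\}$. Functions on $\Z$ denoted by the letters $a$, $b$ and $c$ are regarded as functions of $x$, $y$ and $z$ respectively. A probability measure on $\Pi$ is \emph{$\B$-smooth} if translation by any $(t_1,t_2,t_3)\in m\Pi$ multiplies its values by at most $\exp(\sum_i\|t_i\|_\B)$. This holds if two of the coordinates are independent with $\B$-smooth laws, and shifting applies just as before.

The next lemma finds a region in which $A$ has essentially the largest possible relative density. As in \cite{RS}, we phrase the iteration as an extremal choice. The unequal treatment of $c$ and the pair $a,b$ is an idea from \cite{JLLOS}.

\begin{lemma}[Iteration lemma]\label{lem.iteration}
Suppose that $A\subset[N]^2$ has at least $e^{-s}N^2$ elements. Then there are $\alpha\in[e^{-2s},1]$, a $(J/2)$-refinement $\B$ of $\B_0$, $(\B,\ell D)$-spread functions $a,b\leq\exp(s^{16})$ and $c\leq\exp(s^6)$, and a measure $\nu_0$ on $\Pi$ under which $x$ and $z$ are independent with $\B$-smooth laws, such that
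\begin{equation}\label{eqn.lower}
\nu_0(1_Aabc)\geq(1-O(\eps))\alpha.
\end{equation}
Moreover, if $\nu$ is a measure on $\Pi$ which is smooth for an $\ell D$-refinement of $\B$, and $0\leq a'\leq a$, $0\leq b'\leq b$, $0\leq c'\leq c$, then
\begin{equation}\label{eqn.upper}
\nu(1_Aa'b'c')\leq\alpha\nu(a'b'c')+e^{-s^4/2}\nu(a'b')+e^{-s^{11}}.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{(The choice of $\alpha$)} For $1\leq j\leq s^2$ put $\eta_j:=\exp(-js^4)$ and $\zeta_j:=\exp(-js^{14})$. Let $\alpha_j\geq0$ be minimal such that
\begin{equation}\label{eqn.alphaj}
\nu(1_Aa'b'c')\leq\alpha_j\nu(a'b'c')+\eta_j\nu(a'b')+\zeta_j
\end{equation}
for all $a',b',c':\Z\to[0,1]$ and all $\nu$ which are smooth for a $j\ell^8D$-refinement of $\B_0$. The $\alpha_j$ are non-decreasing and at most $1$. If $x$ and $y$ are independent with laws proportional to $e^{-|\cdot|/N}$ then $A$ has measure at least $e^{-s}/70$, so $\alpha_1\geq e^{-2s}$. Hence $\alpha_j>(1-\eps)\alpha_{j+1}$ for some $j<s^2$. Fix this $j$ and put $\alpha:=\alpha_{j+1}$.

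By minimality of $\alpha_j$ there are a $j\ell^8D$-refinement $\B_1$ of $\B_0$ and a function $c_1:\Z\to[0,1]$ such that, with
\[
\phi:=(1_A-(1-\eps)\alpha)c_1,
\]
the following holds for $i=0$: there are an $i\ell^7D$-refinement $\B_2$ of $\B_1$, a $\B_2$-smooth $\nu$ and $a_1,b_1:\Z\to[0,1]$ with
\[
\nu(\phi a_1b_1)>\eta\nu(a_1b_1)+\zeta,\quad\textrm{where }\eta:=2^i\eta_j\textrm{ and }\zeta:=\exp(-is^7)\zeta_j.
\]
Since $|\phi|\leq1$ this statement forces $\eta<1$, and so $i\leq2s^6$. Fix the largest $i$ for which it holds, together with the corresponding data.

\textbf{(The functions $a$ and $b$)} Shift by $(u,v,-u-v)$, where $u,v\sim\beta_{\B_2^+}$, and average. This gives $\B_2^+$-smooth laws $\nu_1$ for $x$ and $\nu_2$ for $y$ with
\[
(\nu_1\times\nu_2)((\phi-\eta)a_1b_1)>\zeta/2.
\]
In particular $\nu_1(a_1)\nu_2(b_1)\geq\zeta/2$.

Let $S_1$ be the set of $x$ for which the mean of $\phi(x,\cdot)$ under the normalization of $b_1\nu_2$ is at least $\eta/2$. Then $\nu_1(S_1)\geq\eta\nu_1(a_1)/2$. Apply Lemma \ref{lem.spread} to $\B_2^+$, $\nu_1$ and $S_1$ with $R=\ell^5D$, to get a frame $\B_3$, a measure $\nu_1'$ and a function $a$.

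Next let $S_2$ be the set of $y$ for which the mean of $\phi(\cdot,y)$ under the normalization of $a\nu_1'$ is at least $\eta/4$. As $a$ is supported on $S_1$, we have $\nu_2(S_2)\geq\eta\nu_2(b_1)/4$. Apply Lemma \ref{lem.spread} to $\B_3$, $\nu_2$ and $S_2$ with $R=\ell^3D$, to get $\B_4$, $\nu_2'$ and $b$.

Since $\B_4$ is an $\ell^4D$-refinement of $\B_3$, both $a$ and $b$ are $(\B_4,\ell^3D)$-spread. Both $\nu_1'$ and $\nu_2'$ are $\B_4$-smooth, $\nu_1'(a)$ and $\nu_2'(b)$ are at least $1-\eps$, and
\begin{equation}\label{eqn.ab}
(\nu_1'\times\nu_2')(\phi ab)\geq\eta/5,\qquad\|a\|_\infty\|b\|_\infty\leq16\eta^{-2}\zeta^{-1}\leq\exp((j+\tfrac12)s^{14}).
\end{equation}
Each of these two norms is at least $1$, so each is at most $\exp(s^{16})$.

\textbf{(Passing to a common scale)} Put $\beta:=\beta_{\B_4^+}$ and $\sigma:=\beta_{\B_4^{++}}$. Let $\omega_{x,y}$ be the law of
\[
(x+t+u,\ y-t+v,\ -x-y-u-v),\quad\textrm{where }t\sim\beta\textrm{ and }u,v\sim\sigma.
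\]
Conditioning on $t$ shows that $\omega_{x,y}$ is $\B_4^{++}$-smooth and that $\omega_{x,y}(ab)\leq1$. As $\B_4^{++}$ is an $\ell^7D$-refinement of $\B_2$, the maximality of $i$ gives
\[
\omega_{x,y}(\phi ab)\leq2\eta+\exp(-s^7)\zeta\|a\|_\infty\|b\|_\infty\leq3\eta\quad\textrm{for all }x,y.
\]
On the other hand, by shifting, the mean of $\omega_{x,y}(\phi ab)$ under $\nu_1'\times\nu_2'$ is at least $\eta/6$. The function $a\ast\beta$ is at most $1$ and has $\nu_1'$-mean at least $1-2\eps$, so it is less than $1-100\eps$ with probability at most $1/50$. The same goes for $b\ast\beta$. Since $1/6-3/25>1/25$, there are $x_0,y_0$ with
\[
a\ast\beta(x_0)\geq1-100\eps,\quad b\ast\beta(y_0)\geq1-100\eps\quad\textrm{and}\quad\omega_{x_0,y_0}(\phi ab)\geq\eta/25.
\]

\textbf{(The function $c$)} Put
\[
\kappa(u,v):=\E_{t\sim\beta}\,a(x_0+t+u)b(y_0-t+v),
\]
and let $\kappa_A(u,v)$ be the same average with the factor $1_A(x_0+t+u,y_0-t+v)$ included. Take $\mu_1=\mu_2=\sigma$, $\mu_3=\beta$, $F_1(u,t):=a(x_0+t+u)$ and $F_2(v,t):=b(y_0-t+v)$. By Proposition \ref{prop.rectangle}, Lemma \ref{lem.relative} applies to each of these kernels, with $T=F$ and with $1+O(\eps)$ in place of $\alpha$.

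By (\ref{eqn.shift}), outside an event of probability $2e^{-D/4}$ we have
\begin{equation}\label{eqn.uvsmall}
\|u\|_{\B_4^+},\ \|v\|_{\B_4^+}\leq e^{-D/4},
\end{equation}
and then $\deg F_1(u)$ and $\deg F_2(v)$ are at least $1-101\eps$ by smoothness of $\beta$. Lemma \ref{lem.flat} therefore shows that $\|\kappa\|_P\leq2$, and that both (\ref{eqn.uvsmall}) and $\kappa\geq1-O(\eps)$ hold outside an event of probability $2\exp(-s^7)$.

Let $E$ be the event that $\kappa_A>(1-\eps)\alpha\kappa$. By the definition of $\phi$,
\[
\eta/25\leq\omega_{x_0,y_0}(\phi ab)\leq\E\,\kappa1_E\leq2\,\mathbb{P}(E)^{1-1/P},
\]
so $\mathbb{P}(E)\geq\eta/100$. Thus, with probability at least $\eta/200$, we have (\ref{eqn.uvsmall}) and $\kappa_A\geq(1-O(\eps))\alpha$. When this happens, replacing $t$ by $t-u$ and using (\ref{eqn.tv}) shows that $-x_0-y_0-u-v$ lies in
\[
S_3:=\{z:\E_{t\sim\beta}(1_Aab)(x_0+t,-x_0-t-z,z)\geq(1-C\eps)\alpha\},
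\]
for a suitable absolute $C$. The law of $-x_0-y_0-u-v$ is $\B_4^{++}$-smooth. Apply Lemma \ref{lem.spread} to it and $S_3$ with $R=\ell D$, to get $\B$, a measure $\nu_3'$ and a function $c\leq200/\eta_j\leq\exp(s^6)$. Define $\nu_0$ by taking $x-x_0\sim\beta$ and $z\sim\nu_3'$. Then (\ref{eqn.lower}) holds.

\textbf{(Conclusion)} The frame $\B$ is an $(\ell^2+2)D$-refinement of $\B_4$, so $a$ and $b$ are $(\B,\ell D)$-spread. Every $\ell D$-refinement of $\B$ is an $\ell^7D$-refinement of $\B_2$, and hence a $(j+1)\ell^8D$-refinement of $\B_0$. Since $s^2\ell^8D\leq J/2$, this also confirms the standing assumption of \S\ref{sec.smooth}. Finally apply (\ref{eqn.alphaj}), with $j+1$ in place of $j$, to $a'/\|a\|_\infty$, $b'/\|b\|_\infty$ and $c'/\|c\|_\infty$. We have $\eta_{j+1}\|c\|_\infty\leq200\exp(-s^4)$, and $\zeta_{j+1}\|a\|_\infty\|b\|_\infty\|c\|_\infty\leq\exp(-s^{11})$ by (\ref{eqn.ab}). This gives (\ref{eqn.upper}).
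\end{proof}

\section{The sides of the corners}\label{sec.sides}

Keep the notation of Lemma \ref{lem.iteration}, write $\B=(\Gamma,\lambda,m')$, and put
\[
\B[q]:=(\Gamma,e^D\lambda,m'q)\quad\textrm{for }1\leq q\leq V.
\]
These are $D$-refinements of $\B$. Define
\begin{gather*}
F_1(x,z):=(1_Ab)(x,-x-z,z),\qquad F_2(y,z):=(1_Aa)(-y-z,y,z),\\
F_3(x,y):=(1_Ac)(x,y,-x-y),
\end{gather*}
and
\[
\Theta(d):=\E_{(x,y,z)\sim\nu_0}\,a(x)b(y)c(z-d)F_1(x,z-d)F_2(y,z-d)F_3(x,y).
\]
This is a weighted count of the corners of side $d$ in $A$, and the weights are at most $e^\ell$.

\begin{lemma}[Counting lemma]\label{lem.counting}
Suppose that $q\leq V$. Then $\nu(\Theta)\leq8\alpha^3$ for every $\B[q]$-smooth measure $\nu$ on $\Z$, and $\beta_{\B[q]}(\Theta)\geq\alpha^3/2$.
\end{lemma}

\begin{proof}
Let $d\sim\nu$ and $u,v\sim\beta_{\B[q]^+}$. Given $(x_0,y_0,z_0)\in\Pi$, let $\mu_1$, $\mu_2$ and $\mu_3$ be the laws of $x_0+u$, $y_0+v$ and $z_0-d$, multiplied by $a$, $b$ and $c$ respectively. By spreadness each has mass at most $1$. Shift the point of $\Pi$ by $(u,v,-u-v)$ and $d$ by $-u-v$. This gives
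\[
\nu(\Theta)=\E I+O(e^{-\ell}),\quad\textrm{where}\quad I:=\iint F_3\,\langle F_1,F_2\rangle\,d\mu_1\,d\mu_2
\]
and, for the rest of the proof, $\E$ denotes the mean over $(x_0,y_0,z_0)\sim\nu_0$.

Let $f,f':\Z\to[0,1]$. Proposition \ref{prop.rectangle}, applied with $af/\|a\|_\infty$ and $cf'/\|c\|_\infty$, shows that $T(x,z):=b(-x-z)$ satisfies
\[
\iint Tff'\,d\mu_1\,d\mu_3\leq(1+O(\eps))\mu_1(f)\mu_3(f')+e^{-\ell/2}.
\]
Now use (\ref{eqn.upper}) with $a'=af$, $b'=b$ and $c'=cf'$, for the measure under which $x=x_0+u$ and $z=z_0-d$. Averaging first over $z$ shows that $a'b'$ has mean at most $\mu_1(f)$. Therefore
\begin{equation}\label{eqn.F1}
\iint F_1ff'\,d\mu_1\,d\mu_3\leq(1+O(\eps))\alpha\mu_1(f)\mu_3(f')+e^{-s^4/2}\mu_1(f)+e^{-s^{10}}.
\end{equation}
The same holds for $F_2$ and $\mu_2$, and the same reasoning gives
\begin{equation}\label{eqn.F3}
\iint F_3ff'\,d\mu_1\,d\mu_2\leq2\alpha\mu_1(f)\mu_2(f')+e^{-s^{10}}.
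\end{equation}
By Lemma \ref{lem.relative}, the hypotheses of Lemma \ref{lem.flat} hold with $\delta=\sqrt\eps$. H\"older's inequality and (\ref{eqn.F3}) then give
\[
I\leq(3\alpha)^{1-1/P}\|c\|_\infty^{1/P}\cdot2\alpha^2\leq7\alpha^3,
\]
which proves the upper bound.

Now take $\nu=\beta_{\B[q]}$. We may then shift $\nu_0$ by $d$ as well as by $u$ and $v$, so each of
\[
\E\iint F_1\,d\mu_1\,d\mu_3,\qquad\E\iint F_2\,d\mu_2\,d\mu_3,\qquad\E\iint F_3\,d\mu_1\,d\mu_2
\]
equals $\nu_0(1_Aabc)+O(e^{-\ell})$, which is at least $(1-O(\eps))\alpha$. Let $Y_1,Y_2$ be as in Lemma \ref{lem.flat}. Splitting the integral according to $Y_i$, and using (\ref{eqn.F1}) or its analogue with $f=1_{Y_i}$,
\[
\iint F_i\,d\mu_i\,d\mu_3\leq(1+O(\eps))\alpha-\delta\alpha\mu_i(\Z\setminus Y_i)\qquad(i=1,2).
\]
Hence $\E\mu_i(\Z\setminus Y_i)=O(\sqrt\eps)$, and so by (\ref{eqn.F3})
\[
\E\iint_{Y_1\times Y_2}F_3\,d\mu_1\,d\mu_2\geq(1-O(\sqrt\eps))\alpha.
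\]
The exceptional set in Lemma \ref{lem.flat} contributes at most $\exp(s^6-s^7)$ to this integral. It follows that $\E I\geq(1-O(\sqrt\eps))\alpha^3$, which is enough.
\end{proof}

Write $C_A(d)$ for the number of corners of side $d$ in $A$. It is essential in the next result that $M$ does not depend on $Q$ or $m_0$.

\begin{proposition}\label{prop.sides}
Suppose that (\ref{eqn.standing}) holds, and that $A\subset[N]^2$ has at least $e^{-s}N^2$ elements and is symmetric about some point. Put $M:=\exp(7J^2)$. Then there are a positive multiple $m\leq m_0Q^{5J^3}$ of $m_0$, and an $(M,Q)$-admissible measure $g$ on $[X]$, where $X:=\lfloor(N-1)/m\rfloor$, such that
\[
g(n)\leq MX^{-3}C_A(mn)\quad\textrm{for all }n.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem.bohr}, the quantity $\pi(q):=m'qZ_{\B[q]}/N$ lies in $[e^{-2J^2},3]$ for $q\leq V$, so it can double at most $4J^2$ times. Hence there is a $q_1\leq Q^{4J^2}$ with $\pi(q_1q)\leq2\pi(q_1)$ for all $q\leq Q$. Put $m:=m'q_1$ and $\beta:=\beta_{\B[q_1]}$. Since $\wh\beta\geq0$, for all $v$ and all $q\leq Q$ we have
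\[
\beta(mv+mq\Z)\leq\beta(mq\Z)=Z_{\B[q_1q]}/Z_{\B[q_1]}\leq2/q.
\]
Conditioning $\beta$ on $mv+mq\Z$ gives a $\B[q_1q]$-smooth measure. By Lemma \ref{lem.counting}, the function $G(n):=\beta(mn)\Theta(mn)$ therefore satisfies
\[
\sum_nG(n)\geq\alpha^3/2\quad\textrm{and}\quad\sum_{n\in v+q\Z}G(n)\leq16\alpha^3/q.
\]
It is supported on $[-X,X]$. As $\beta\leq\beta(0)\leq e^{2J^2}/X$, we also have $G\leq e^{2J^2+\ell}/X$, and this is negligible beside $\alpha^3$ by (\ref{eqn.standing}). So for one choice of sign, $n\mapsto G(\pm n)$ has mass at least $\alpha^3/5$ on $[X]$. Let $g$ be its normalization there. Then (A1) and (A3) hold.

By (\ref{eqn.sup}), conditioning $\nu_0$ on a coset of $m\Pi$ gives a measure bounded by $\beta(0)^2$. Consequently $n\mapsto\Theta(mn)$ is a convex combination of functions of the form
\[
e^\ell\beta(0)^2\sum_{x,y}f_0(x,y)f_1(x+n,y)f_2(x,y+n).
\]
Here the $f_i$ take values in $[0,1]$ and are supported on the rescaled intersection of $A$ with a coset, which lies in a square of side $X+1$. The symmetry of $A$ gives $C_A(-d)=C_A(d)$, so
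\[
g(n)\leq5\alpha^{-3}e^\ell\beta(0)^3C_A(mn)\leq MX^{-3}C_A(mn).
\]

Lastly, for $h$ supported on $[X]$ and any $\theta\in\T$,
\[
\Bigl|\sum_{x,y,n}f_0(x,y)f_1(x+n,y)f_2(x,y+n)e(\theta n)h(\pm n)\Bigr|\ll X^3\|h\|_{U^3[X]}.
\]
To see this, embed in $\Z/10X\Z$ and change variables to $x$, $y$ and $x+y+n$. Each $f_i$ then omits a different variable, and three applications of the Cauchy--Schwarz inequality remove them all. Since $\wh\beta\geq0$, the function $n\mapsto\beta(mn)/\beta(0)$ is an average of characters $e(\theta n)$. Hence $|g(h)|\ll\alpha^{-3}e^{6J^2+\ell}\|h\|_{U^3[X]}$, which gives (A2).
\end{proof}

\section{Proof of Theorem \ref{thm.main}}\label{sec.proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
By averaging, there is a $w\in[2N]^2$ for which $A':=A\cap(w-A)$ has at least $\rho^2N^2/4$ elements. This set is symmetric about $w/2$. Choose a large even $s=O(\log(3/\rho))$ with $e^{-s}\leq\rho^2/4$, and put
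\[
K:=7J^2=s^{O(1)}\quad\textrm{and}\quad Q:=\exp(K^6).
\]
If $c_0$ is small enough and $C_0$ is large enough then $\log N\geq K^{C_1}$. Let $m_0$ be given by Proposition \ref{prop.primes}. Since $Q^{5J^3}\leq\exp(K^8)$, condition (\ref{eqn.standing}) holds, and Proposition \ref{prop.sides} applied to $A'$ provides $m$ and $g$ satisfying the hypotheses of Proposition \ref{prop.primes}. As $m\leq\exp(3K^{26})$, we conclude that
\[
\sum_pC_A(p-1)\geq e^{-K}X^3g(\{n:mn+1\textrm{ is prime}\})\geq\exp(-K^{27})\frac{N^3}{\log N}.
\]
This is the stated bound, because $K^{27}\leq(\log(3/\rho))^{C_0}$ when $C_0$ is large.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.roth}]
The set $\{(x,y)\in[3N]^2:x+2y-2N\in A\}$ has at least $N|A|$ elements, and a corner of side $d$ in it gives a three-term progression of common difference $d$ in $A$. By Theorem \ref{thm.main}, $|A|\leq9N\exp(-(\log3N)^{c_0})$ for all large $N$.
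\end{proof}

\end{document}
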